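\documentclass{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Ind}{\operatorname{Ind}}

\title[A uniform dimension gap for the spectrum]{A uniform dimension gap for the spectrum of translation flows and interval exchange transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the maximal spectral type of every interval exchange transformation on $d$ intervals, for every invariant measure, is carried by a set of packing dimension at most $1-c$, where $c>0$ depends only on $d$. The same holds for the flow in every direction on every translation surface, with a gap depending only on the genus.

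These results come from a bound which beats square-root cancellation by a power. As functions of the frequency, twisted Birkhoff sums of length $N$ have $L^1$ norm at most $CN^{1/2-c}$. The bound is uniform over all interval exchanges on $d$ intervals, and the supremum over starting points may be taken inside the integral.

The proof is an induction on $d$ using return words. Its key ingredient is algebraic: absolutely continuous spectrum would force a finite linear relation among correlations, and such a relation defines a canonical length which is incompatible with recurrence of the renormalization.
\end{abstract}

\maketitle

Translation flows, and the interval exchange transformations (IETs) which are their Poincar\'e maps, describe the orbits of area-preserving flows on surfaces and of billiards in rational polygons. Katok \cite{Ka} proved in 1980 that none of them is mixing. His theorem applies to every IET, but it does not exclude a subspace of $L^2$ on which the spectrum is absolutely continuous. Whether such a subspace can exist is a well-known question, recorded as open in \cite[\S8]{FMZ}. The answer is negative for almost every IET by Veech's rigidity theorem \cite{Ve}, and for all IETs of three intervals by recent work of Berk \cite{Be}.

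Rigidity is also what drives the known results on smooth flows. Chaika, Fr\k{a}czek, Kanigowski and Ulcigrai \cite{CFKU} strengthened Katok's argument to a criterion for singular spectrum, and applied it to typical locally Hamiltonian flows in genus two with isomorphic saddles. Typical minimal flows with simple saddles in any genus were treated in \cite{FKU}. The criterion needs towers which fill almost all of the space, and many IETs have no such towers.

Here we consider \emph{all} IETs and translation flows, and ask how close their spectrum can come to being absolutely continuous. We prove that it stays a definite distance away. Its dimension is smaller than one by an amount which depends only on the topology, and not on the surface, the direction or the invariant measure.

\section{Main results}

We write $e(t)=e^{2\pi it}$ and denote the unit circle by $\T$. A set has \emph{packing dimension} at most $s$ if, for each $s'>s$, it is a countable union of sets of upper box dimension at most $s'$. The packing dimension bounds the Hausdorff dimension from above.

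\subsection{Dimension of the spectrum}

\begin{thm}[Dimension gap for translation flows]\label{thm:flow}
For every $g\geq1$ there is $c>0$ with the following property. For every translation surface of genus $g$, every direction and every invariant probability measure of the flow in that direction, the maximal spectral type is carried by a set of packing dimension at most $1-c$.
\end{thm}

By unfolding, this applies to every direction in every rational polygon. It is deduced from a statement on special flows. An \emph{IET on $d$ intervals} is a bijection of $I=[0,1)$ which is a translation on each interval of a partition $I_1,\dots,I_d$. Throughout, intervals of this kind are closed on the left and open on the right. The special flow over $T$ under a roof $f$ is denoted by $T^f$.

\begin{thm}[Dimension gap for IETs]\label{thm:iet}
For every $d$ there is $c>0$ with the following property. Let $T$ be any IET on $d$ intervals, endowed with any invariant Borel probability measure, and let $f>0$ be constant on each $I_a$. Then the maximal spectral types of $T$ and of $T^f$ are carried by sets of packing dimension at most $1-c$.
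\end{thm}

In particular the spectrum is purely singular, which answers the question above.

\subsection{Twisted Birkhoff sums}

Both theorems follow from an estimate in which no invariant measure appears. Put $S_kf=\sum_{j<k}f\circ T^j$ and $\xi^{(k)}=\prod_{j<k}\xi\circ T^j$.

\begin{thm}[Power saving for twisted sums]\label{thm:sums}
For every $d$ there are $C,c>0$ with the following property. Let $T$ be any IET on $d$ intervals, and let $f:I\to[1,\infty)$ and $\xi:I\to\T$ be constant on each $I_a$. For every right-continuous $\varphi$ of bounded variation, every $N\geq1$ and every interval $\Delta$ of length one,
\[
\int_\Delta\ \sup_{x\in I,\ n\leq N}\Big|\sum_{0\leq k<n}\xi^{(k)}(x)\,e\big(\theta S_kf(x)\big)\,\varphi(T^kx)\Big|\,d\theta\leq C\|\varphi\|_{BV}\,N^{1/2-c}.
\]
\end{thm}

For a single $x$, orthogonality gives this bound with $c=0$. The gain has the following consequences.

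\begin{cor}\label{cor:main}
For every $d$ there is $c>0$ such that the following hold for every IET $T$ on $d$ intervals and every $\varphi$ as above.
\begin{itemize}
\item[$(i)$] For Lebesgue almost every $\theta$, $\ \sup_x|\sum_{n<N}e(n\theta)\varphi(T^nx)|=O(N^{1/2-c})$.
\item[$(ii)$] If $\liminf\frac1N\sum_{n<N}|\varphi(T^nx)|^2>0$, then $\sup_\theta|\sum_{n<N}e(n\theta)\varphi(T^nx)|\geq N^{1/2+c}$ for large $N$.
\item[$(iii)$] For every invariant probability measure $\nu$ and every non-zero $F\in L^2(\nu)$, we have $\sum_{n\leq N}|\langle F\circ T^n,F\rangle|^2\geq N^c$ for large $N$.
\end{itemize}
\end{cor}

Thus no IET satisfies square-root bounds uniformly in the frequency, and no observable has square-summable correlations. Our constants come from a compactness argument and are not effective. Roofs with logarithmic singularities, such as those of \cite{CFKU,FKU}, are not covered.

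\subsection{Strategy of the proof}

To a finite itinerary $w$ we attach the $L^1$ norm $\|w\|$ of its exponential sum, maximized over all roofs and weights. Up to constants, this norm is submultiplicative under substitutions. The substitutions we use are given by return words. An itinerary has at most $d$ return words to a letter, and each of them is, apart from its first letter, an itinerary for $d-1$ intervals. This allows an induction on $d$: long return words save a power by the inductive hypothesis. Cylinders, non-minimality and all other degenerations are handled in this way.

What remains are IETs whose renormalizations stay in a compact set. For these we must exclude absolutely continuous spectrum, for every roof and weight. A vector with decaying correlations gives, in limits of the renormalization, an infinite linear combination of correlations of step functions which vanishes at all non-zero times. A dimension count makes this combination finite. We then expand step functions along the orbits of the $d-1$ discontinuities. These coordinates do not change under inducing, so the leading coefficients of the finite relation define a length which does not depend on the scale. Measured in units of the current interval, this length increases at each renormalization step. That is impossible in a stationary process.

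Several ingredients have a history. $L^1$ norms of trigonometric polynomials were used to prove singularity by Bourgain \cite{Bo}. Derived words are due to Durand \cite{Du}, and return words of IETs were counted by Vuillon \cite{Vu}. The action of inducing on twisted sums is the twisted cocycle of Bufetov--Solomyak and Forni \cite{BS,Fo}. Our jump series are analogous to the kneading increments of Milnor and Thurston \cite{MTh}. Lemma~\ref{lem:finite} combines a F{\o}lner count, as in \cite{El}, with an argument familiar from zero estimates in transcendence theory.

\subsection{Structure of the paper}

Section~\ref{sec:background} introduces return words and weighted flows. Section~\ref{sec:criterion} shows that a bound $o(\sqrt N)$ improves itself to a power saving. Section~\ref{sec:verify} proves the bound $o(\sqrt N)$ and then the main results. It uses Proposition~\ref{prop:bounded}, which is proved in Section~\ref{sec:bounded}. That section does not depend on Sections~\ref{sec:criterion} and~\ref{sec:verify}.

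\section{Return words and weighted flows}\label{sec:background}

\subsection{Partial exchanges and return words}

A \emph{partial exchange on $d$ intervals} is an injective map $S:I_1\cup\dots\cup I_d\to\R$ which is a translation on each of the disjoint non-empty intervals $I_a$. For a word $u=u_0\dots u_{k-1}$, the \emph{cylinder} $[u]=\{y:S^jy\in I_{u_j},\ 0\leq j<k\}$ is an interval on which $S^k$ is a translation. We call $u$ an \emph{itinerary} if $[u]\neq\emptyset$. We write $|u|$ for its length and $|u|_a$ for the number of occurrences of $a$.

A \emph{$d$-word} is an itinerary of some partial exchange on at most $d$ intervals. Factors of $d$-words are $d$-words. A $d$-word with fewer than $d$ distinct letters is a $(d-1)$-word, since unused intervals can be deleted.

A \emph{return word} to the letter $a$ is a word $u$ which starts with $a$, contains no other $a$, and has $[ua]\neq\emptyset$. The first return map $S_a$ to $I_a$ is a partial exchange of the intervals $[ua]$. The \emph{cut points} of an IET $S$ are the $d-1$ endpoints of the $I_a$ in $(0,1)$. Those of $S^{-1}$ are defined by the intervals $SI_a$.

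\begin{lem}[Return words]\label{lem:return}
Let $S$ be a partial exchange on $d$ intervals. Each letter $a$ has at most $d$ return words. If $S$ is an IET and $a$ has exactly $d$ return words, then:
\begin{itemize}
\item[$(i)$] the cut points of $S_a$ are the points $S^{-m}\beta$, where $\beta$ runs over the cut points of $S$ and $m\geq1$ is least with $S^{-m}\beta\in I_a$; no $S^{-j}\beta$, $1\leq j\leq m$, is an endpoint of an $I_b$;
\item[$(ii)$] the cut points of $S_a^{-1}$ are the points $S^{m}\beta'$, where $\beta'$ runs over the cut points of $S^{-1}$ and $m\geq0$ is least with $S^{m}\beta'\in I_a$; no $S^{j}\beta'$, $0\leq j\leq m$, is an endpoint of an $I_b$;
\item[$(iii)$] every orbit meets $I_a$.
\end{itemize}
\end{lem}

\begin{proof}
Order a finite family of return words by the position of their cylinders, and let $u,u'$ be consecutive. The words $ua$ and $u'a$ have a maximal common prefix $p$, followed by letters $b$ and $b'$ with $I_b$ to the left of $I_{b'}$. The interval $S^{|p|}[p]$ contains the right endpoint $\beta$ of $I_b$. The point $S^{-|p|}\beta$ is the first backward visit of $\beta$ to $I_a$, so it is determined by $b$. It lies between $\sup[ua]$ and $\inf[u'a]$. Hence different consecutive pairs give different letters $b$, and $I_b$ is never the rightmost interval. There are therefore at most $d-1$ pairs.

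If $S$ is an IET, the cylinders $[ua]$ partition $I_a$ by Poincar\'e recurrence. So $S^{-|p|}\beta$ is the common endpoint of $[ua]$ and $[u'a]$, and it is interior to $[p]$. With $d$ return words, all the $d-1$ cut points $\beta$ occur. This proves $(i)$. To get $(ii)$, apply $(i)$ to $S^{-1}$ and the interval $SI_a$, and then apply $S^{-1}$.

The set $Y$ of points whose orbit meets $I_a$ is an invariant finite union of intervals. By $(i)$ it contains every cut point in its interior. So $S$ permutes the boundary points of $Y$ in $(0,1)$, and each of them has a periodic orbit avoiding all endpoints. All points near such a point have the same infinite itinerary, so it cannot be a boundary point. Thus $Y=I$.
\end{proof}

If $a$ occurs in a $d$-word $w$, we can write uniquely $w=p\,u_1\cdots u_m\,s$, where $p$ contains no $a$, the $u_j$ are return words, and $s$ starts with $a$ and contains no other $a$. The \emph{derived word} $\partial_aw$ is $u_1\cdots u_m$, read as a word of length $m=|w|_a-1$ in the alphabet of return words. It is an itinerary of $S_a$, hence a $d$-word.

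\subsection{Weighted flows and renormalization}

A \emph{system} is a triple $x=(S,h,\chi)$, consisting of an IET $S$ on $d$ intervals, heights $h\in(0,\infty)^d$ and weights $\chi\in\T^d$. For $v\in\Z^d$ put $\chi(v)=\prod\chi_a^{v_a}$. For a word $u$, let $h(u)$ be the sum of the heights and $\chi(u)$ the product of the weights of its letters. Let $v_m(y)\in\Z^d$, $m\in\Z$, be the additive cocycle over $S$ such that $v_1$ equals the $a$-th basis vector on $I_a$.

Let $X=\bigcup_aI_a\times[0,h_a)$, with Lebesgue measure. Extend each $F\in L^2(X)$ to $I\times\R$ by
\[
F\big(y,s+h\cdot v_m(y)\big)=\chi(v_m(y))\,F(S^my,s).
\]
The \emph{flow} of $x$ is the unitary group $V_tF(y,s)=F(y,s+t)$. For trivial weights it is the Koopman group of a special flow.

If the letter $a$ has $d$ return words, we define a new system $\Ind_ax$. Its IET is $S_a$ rescaled to $I$. The interval of a return word $u$ has height $|I_a|\,h(u)$ and weight $\chi(u)$.

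\begin{defn}
A system $x_0$ on $d\geq2$ intervals is \emph{bounded} if there is an infinite sequence $x_{k+1}=\Ind_{a_k}x_k$ along which the lengths of all intervals and all heights stay in a compact subset of $(0,\infty)$.
\end{defn}

\begin{prop}[Bounded systems]\label{prop:bounded}
The flow of a bounded system has singular spectrum.
\end{prop}

\subsection{Previous results on spectra and twisted sums}

We refer to \cite{KL} for a survey. Upper bounds for twisted sums of the form $N^{1-\varepsilon}$ are known for typical translation flows and IETs of higher genus; see \cite{BSh,Fo,AFS}. They bound the dimension of spectral measures from below. In the other direction, Bufetov and Solomyak \cite{BS} related local dimensions to the top exponent of the twisted cocycle. They showed that the spectrum is singular when this exponent is less than half of the untwisted one. This has been verified for various classes of substitutions; see for instance \cite{BS2,RS}. Theorem~\ref{thm:sums} gives an inequality of this kind for all IETs at once, with a uniform gap. It cannot be a consequence of linear complexity or of finite rank, since the Rudin--Shapiro system has both properties and has a Lebesgue component \cite{Qu}.

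\section{A criterion for power saving}\label{sec:criterion}

\subsection{The norm of a word}

Given heights, weights and a word $w=w_0\dots w_{n-1}$, let
\[
P_w(\theta)=\sum_{0\leq k<n}\chi(w_0\dots w_{k-1})\,e\big(\theta\,h(w_0\dots w_{k-1})\big).
\]
Let $P_{w,a}$ be the part of this sum over those $k$ with $w_k=a$. Define
\[
\|w\|=\sup\int_0^1|P_w(\theta)|\,d\theta,\qquad \Lambda_d(n)=\max\{\|w\|:w\text{ a $d$-word},\ |w|\leq n\},
\]
where the supremum is over all weights and all heights $h_a\geq1$. A shift of $\theta$ only changes the weights, so $[0,1]$ can be replaced by any interval of length one. Clearly $\|uv\|\leq\|u\|+\|v\|$.

The frequencies of $P_w$ are $1$-separated. So the mean value theorem for exponential sums \cite{MV} bounds the mean square of $P_w$ on a unit interval by $2|w|$, and
\begin{equation}\label{eq:trivial}
\|w\|\leq2\sqrt{|w|}.
\end{equation}
Up to a unimodular factor, $P_{w,a}$ is the sum of one unimodular term and of $P_{\partial_aw}$, taken with the heights $h(u)\geq h_a$ and the weights $\chi(u)$. Rescaling $\theta$ gives, for every $d$-word $w$, all positive heights and every interval $\Delta$ of length $1/h_a$,
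\begin{equation}\label{eq:letter}
\frac1{|\Delta|}\int_\Delta|P_{w,a}|\,d\theta\leq2\Lambda_d(|w|_a).
\end{equation}

If $U_b$ are non-empty words, $U(v)$ denotes the word obtained from $v$ by substituting $U_b$ for each letter $b$.

\begin{lem}[Substitution inequality]\label{lem:subst}
There is an absolute constant $C_0$ such that, for every $d$-word $v$,
\begin{equation}\label{eq:subst}
\|U(v)\|\leq C_0\sum_b\|U_b\|\,\Lambda_d(|v|_b).
\end{equation}
Moreover, for all weights and all heights $h_a\geq0$ such that $h(U_b)\geq1$ for every $b$,
\begin{equation}\label{eq:substlocal}
\int_0^1|P_{U(v)}|\,d\theta\leq C_0\sum_b\Lambda_d(|v|_b)\int_\R\frac{|P_{U_b}(\theta)|}{1+\theta^2}\,d\theta .
\end{equation}
\end{lem}

\begin{proof}
We have $P_{U(v)}=\sum_bP_{U_b}P_{v,b}$, where $P_{v,b}$ is formed with the heights $h(U_c)$ and the weights $\chi(U_c)$. Fix $b$ and put $H=h(U_b)$. The frequencies of $P_{U_b}$ lie in $[0,H]$. Convolving with a dilate of a fixed Schwartz function, we get $|P_{U_b}|\leq|P_{U_b}|*k_H$, where $k_H(\theta)=CH/(1+H^2\theta^2)$. Cover $[0,1]$ by at most $2H$ consecutive intervals of length $1/H$ and apply \eqref{eq:letter} on each. This gives
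\[
\int_0^1k_H(\theta-\theta')\,|P_{v,b}(\theta)|\,d\theta\leq \frac{C'\Lambda_d(|v|_b)}{1+\theta'^2},
\]
and \eqref{eq:substlocal} follows by Fubini's theorem. Splitting $\R$ into unit intervals and enlarging $C_0$ gives \eqref{eq:subst}.
\end{proof}

\subsection{Derivation sequences}

In the rest of this section, and in \S\ref{sec:qualitative}, we fix $d\geq2$ and make the inductive hypothesis
\begin{equation}\label{eq:hyp}
\Lambda_{d-1}(n)\leq An^\beta\quad\text{for all }n,\qquad\text{with }0<\beta<1/2.
\end{equation}

A \emph{derivation sequence} of a $d$-word $w$ is a sequence $w^0=w$, $w^{i+1}=\partial_{a_i}w^i$, where $a_i$ is any letter occurring in $w^i$. Each letter $a$ of $w^i$ stands for a factor $U^i_a$ of $w$, called a \emph{block of level $i$}. Thus $U^0_a=a$ and $U^{i+1}_u=U^i(u)$. Note that $|U^i_a|\,|w^i|_a\leq|w|$. Let $\ell_i$ be the maximal length of a block of level $i$.

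The sequence is \emph{standard} if each $a_i$ is chosen with $|U^i_{a_i}|=\ell_i$. In that case every block of level $i+1$ has length at least $\ell_i$.

\begin{lem}[Estimates along a derivation sequence]\label{lem:derive}
There are constants $C_1,C_2,E_0,E_1,\dots$, depending only on $d$, $A$ and $\beta$, such that for every derivation sequence of a $d$-word $w$ of length $n$:
\begin{itemize}
\item[$(i)$] $\|U^i_a\|\leq C_1^i|U^i_a|^\beta$;
\item[$(ii)$] $\|w\|\leq E_in^\beta+C_0\sum_a\|U^i_a\|\,\Lambda_d(|w^i|_a)$;
\item[$(iii)$] $\|w\|\leq E_in^\beta$ if $w^i$ has fewer than $d$ distinct letters;
\item[$(iv)$] $\|w\|\leq E_{i+2}n^\beta+C_2n^\beta\big(\ell_i|w^{i+2}|\big)^{1/2-\beta}$.
\end{itemize}
\end{lem}

\begin{proof}
Call a word \emph{deficient} if it is a $(d-1)$-word, possibly preceded by one more letter. Suppose that $\|U_b\|\leq B|U_b|^\beta$ for each of at most $d$ letters $b$, and that $v$ is a deficient word in these letters. Then \eqref{eq:subst} and \eqref{eq:hyp} give
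\begin{equation}\label{eq:deficient}
\|U(v)\|\leq C_1B\,|U(v)|^\beta,\qquad C_1=1+dC_0A.
\end{equation}
Return words are deficient, so $(i)$ follows by induction.

The prefix and the suffix discarded at each derivation are deficient too. Hence $w$ is the concatenation of $U^i(w^i)$ and of $2i$ words of norm at most $C_1^in^\beta$. Put $E_i=(2i+1)C_1^{i+1}$. Applying \eqref{eq:subst} to $U^i(w^i)$ gives $(ii)$, and applying \eqref{eq:deficient} gives $(iii)$.

By \eqref{eq:trivial}, $\|U^i_a\|\leq2\ell_i^{1/2-\beta}|U^i_a|^\beta$. Two applications of \eqref{eq:deficient} give $\|U^{i+2}_a\|\leq2C_1^2\ell_i^{1/2-\beta}|U^{i+2}_a|^\beta$. Insert this and \eqref{eq:trivial} in $(ii)$ at level $i+2$. Since $|U^{i+2}_a|^\beta|w^{i+2}|_a^{1/2}\leq n^\beta|w^{i+2}|^{1/2-\beta}$, we obtain $(iv)$.
\end{proof}

\subsection{The criterion}

\begin{prop}[Self-improvement]\label{prop:criterion}
Assume \eqref{eq:hyp} and $\Lambda_d(n)=o(\sqrt n)$. Then $\Lambda_d(n)=O(n^\gamma)$ for some $\gamma<1/2$.
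\end{prop}

\begin{proof}
Put $\delta=1/(2dC_0)$. Choose $k\geq2$ with $\Lambda_d(m)\leq\frac\delta2\sqrt m$ for $m\geq k$. Choose $L$ with $C_1^km^\beta\leq\delta m^{(2\beta+1)/4}$ for $m\geq L$. Finally choose $\gamma\in[\frac{2\beta+1}4,\frac12)$ with $L^{1/2-\gamma}\leq2$. We prove $\Lambda_d(n)\leq2E_kn^\gamma$ by induction on $n$.

Let $w$ be a $d$-word of length $n$, and take a standard derivation sequence. If some $w^i$ with $i\leq k$ has fewer than $d$ letters, Lemma~\ref{lem:derive}$(iii)$ gives the bound. Otherwise at least two different return words occur at each step, so $\ell_{i+1}>\ell_i$. Hence each block $U$ of level $k$ has $|U|\geq\ell_{k-1}\geq k$.

Each such block satisfies $\|U\|\leq\delta|U|^\gamma$. For $|U|\leq L$ this follows from the choice of $k$ and $\gamma$, and for $|U|>L$ from Lemma~\ref{lem:derive}$(i)$. Since $|w^k|_a<n$, Lemma~\ref{lem:derive}$(ii)$ and the induction on $n$ give
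\[
\|w\|\leq E_kn^\beta+C_0\sum_a\delta|U^k_a|^\gamma\cdot2E_k|w^k|_a^\gamma\leq E_kn^\beta+2dC_0\delta E_kn^\gamma\leq2E_kn^\gamma.\qedhere
\]
\end{proof}

\section{Reduction to bounded systems and proof of the main results}\label{sec:verify}

\subsection{The qualitative bound}\label{sec:qualitative}

\begin{prop}\label{prop:qual}
Assume \eqref{eq:hyp}. Then $\Lambda_d(n)=o(\sqrt n)$.
\end{prop}

\begin{proof}
Suppose that there are $\delta>0$ and a sequence of $d$-words $w$, with lengths $n\to\infty$, such that $\|w\|\geq\delta\sqrt n$. Take a standard derivation sequence of each of them. In Steps 1 and 2 the level $i$ is fixed and $n$ is large in terms of $i$.

\smallskip
\noindent{\it Step 1 (return words are short and frequent).}
Let $a$ be any letter of $w^i$ and $u$ any letter of $\partial_aw^i$. Apply Lemma~\ref{lem:derive} to the sequence which is standard up to level $i$ and then derives at $a$ and at $u$. By $(iii)$, both $w^i$ and $\partial_aw^i$ have exactly $d$ letters. By $(iv)$, the return word $u$ occurs at least $\eta n/\ell_i$ times, where $\eta\in(0,1)$ does not depend on $i$. Consequently $|U^i(u)|\leq\ell_i/\eta$.

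In particular $\ell_{i+1}\leq\ell_i/\eta$. So at every level the blocks have lengths in $[\eta\ell_i,\ell_i]$, and $|w^i|\leq n/(\eta\ell_i)$. Fix an integer $M\geq\eta^{-2}$. We have shown that each letter has $d$ return words in $w^i$, each of length at most $M$ and of frequency at least $1/M$.

Pass to a diagonal subsequence, so that for each $i$ these return words, the letter $a_i$ and the blocks $U^i_a$ are eventually independent of $n$. By Lemma~\ref{lem:derive}$(ii)$ and \eqref{eq:trivial},
\begin{equation}\label{eq:nodecay}
\max_a\ \|U^i_a\|\big/\sqrt{|U^i_a|}\geq\delta':=\delta/(4dC_0)\qquad\text{for all }i.
\end{equation}

\smallskip
\noindent{\it Step 2 (the limit IET).}
Each $w$ is the itinerary of an orbit $y_0,\dots,y_{n-1}$ of a partial exchange $S$. We may assume that the order of the intervals $I_a$ and the order of their images do not depend on $n$, and that the letter frequencies converge. Let $S_0$ be the IET with these two orders and with the limit frequencies as lengths.

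Let $r_k$ be the rank of $y_k$ among the points of the orbit, ties being broken by time. If $w_k=a$, then
\[
r_{k+1}=r_k+\sum_{SI_b<SI_a}|w|_b-\sum_{I_b<I_a}|w|_b+O(1).
\]
So the points $r_k/n$ are equidistributed in $I$. Away from the cut points they lie in the interval labelled $w_k$, and they follow $S_0$ with an error tending to zero. Hence the frequency in $w$ of any word tends to the measure of its cylinder for $S_0$.

Suppose that the same is true for $w^i$ and an IET $S_i$. The return words of Step 1 have cylinders of positive measure, so by Lemma~\ref{lem:return} they are exactly the return words of $S_i$. Let $S_{i+1}$ be the rescaled first return map of $S_i$ to the interval of $a_i$. Occurrences of $u_1\dots u_r$ in $w^{i+1}$ correspond to occurrences of $u_1\cdots u_ra_i$ in $w^i$. So the statement on frequencies holds at level $i+1$ as well.

Every $S_i$ has $d$ intervals, of length at least $1/M$. By Lemma~\ref{lem:return}$(iii)$, each of its itineraries of length $M$ contains all letters. The map $S_i$ is the rescaled first return map of $S_0$ to an interval $J_i$, and
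\[
|J_i|/M\leq|J_{i+1}|\leq(1-1/M)|J_i|.
\]
The towers over $J_i$ fill $I$. They have itineraries $U^i_a$ and bases of length between $|J_i|/M$ and $|J_i|$. Therefore, for any non-zero vector of heights $h\geq0$, with mean $\bar h=\sum_a|I_a|h_a$,
\begin{equation}\label{eq:kac}
\bar h\leq|J_i|\max_ah(U^i_a)\leq M\bar h.
\end{equation}
In particular $1\leq|J_i|\ell_i\leq M$. Since blocks of the same level have comparable lengths, there is $k_0$ such that every block of level $i+k_0$ is made of at least $M$ blocks of level $i$. It then contains all of them. With \eqref{eq:kac} this gives
\begin{equation}\label{eq:balanced}
M^{-k_0}\bar h\leq|J_i|\,h(U^i_a)\leq M\bar h\qquad\text{for all $a$ and all }i\geq k_0.
\end{equation}
Thus, for every such $h$ and every $\chi$, the system
\[
x(h,\chi)=\big(S_{k_0},\ (h(U^{k_0}_a))_a,\ (\chi(U^{k_0}_a))_a\big)
\]
is bounded. Moreover, $h(U^i_a)\geq\max_bh_b$ for $i\geq k_0$.

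\smallskip
\noindent{\it Step 3 (one choice of heights and weights).}
By \eqref{eq:nodecay}, for each $k$ there are a block $U$ of level $k$, heights $h\geq1$ and weights with $\int_0^1|P_U|\geq\frac{\delta'}2\sqrt{|U|}$. Cover $[0,1]$ by at most $2\max h$ intervals of length $1/\max h$, keep the one on which $|P_U|$ has the largest integral, and rescale it to $[0,1]$. We obtain weights, and heights with $\max h=1$, for which $\int_0^1|P_U|\geq\frac{\delta'}4\sqrt{|U|}$.

For $k_0\leq i\leq k$ we have $U=U^i(v)$, where $v$ is an itinerary of $S_i$ and $|v|_b\leq|U|/|U^i_b|$. So \eqref{eq:substlocal} and \eqref{eq:trivial} give
\begin{equation}\label{eq:fixed}
\sum_b|U^i_b|^{-1/2}\int_\R\frac{|P_{U^i_b}(\theta)|}{1+\theta^2}\,d\theta\geq\frac{\delta'}{8C_0}.
\end{equation}
Let $k\to\infty$ along a subsequence on which $(h,\chi)$ converges. By dominated convergence, the limit pair $(h,\chi)$ satisfies \eqref{eq:fixed} for all $i\geq k_0$. We fix this pair.

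\smallskip
\noindent{\it Step 4 (singularity contradicts \eqref{eq:fixed}).}
Let $(V_t)$ be the flow of $x=x(h,\chi)$, whose heights are at least $1$. Write $U^i_b=U^{k_0}(v^i_b)$. Then
\[
P_{U^i_b}=\sum_cP_{U^{k_0}_c}\,P_{v^i_b,c},
\]
where the last factors use the heights and weights of $x$.

Fix $c$, and let $F\in L^2(X)$ be the indicator function of $I_c\times[0,1)$. On the tower with itinerary $v^i_b$, the extension of $F$ is a function $G^i_b(s)$ of the height alone. Extending $G^i_b$ by zero, we have
\[
\int G^i_b(s)e(\theta s)\,ds=P_{v^i_b,c}(\theta)\int_0^1e(\theta s)\,ds.
\]
The base of this tower has length $\lambda^i_b$ comparable to $1/|U^i_b|$. Consider the measures
\[
d\mu_i=\sum_b\lambda^i_b\,\Big|\int G^i_b(s)e(\theta s)\,ds\Big|^2d\theta .
\]
Only points within distance $|t|$ of the ends of the towers distinguish the two sides of
\[
\int e(-t\theta)\,d\mu_i(\theta)=\langle V_tF,F\rangle+O(|t|\,|J_i|).
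\]
So $\mu_i$ converges weakly to the reflection $\sigma$ of the spectral measure of $F$. By Proposition~\ref{prop:bounded}, $\sigma$ is singular.

Every bounded interval contains closed sets $E$ of almost full length with $\sigma(E)=0$, and then $\mu_i(E)\to0$. Hence $|U^i_b|^{-1/2}P_{v^i_b,c}\to0$ in measure on bounded intervals. These functions have bounded mean square on unit intervals, and the $P_{U^{k_0}_c}$ are bounded. So the left side of \eqref{eq:fixed} tends to zero, a contradiction.
\end{proof}

\subsection{Final arguments}

The $L^1$ norm of the Dirichlet kernel gives $\Lambda_1(n)=O(\log(n+1))$. By induction, Propositions~\ref{prop:qual} and~\ref{prop:criterion} show that for every $d$ there is $\gamma_d\in[1/3,1/2)$ with
\begin{equation}\label{eq:power}
\Lambda_d(n)=O(n^{\gamma_d}).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:sums}]
We have $\varphi=\varphi(0)+\int_{(0,1)} 1_{[b,1)}\,d\varphi(b)$. After adding $b$ as a cut point, which replaces $d$ by $d+1$, it suffices to treat $\varphi=1_{I_a}$. The sums are then the $P_{w,a}$, with heights $f$ and weights $\xi$. Let $m(N)$ be the integral over $\Delta$ of the maximum of $|P_{w,a}|$ over all itineraries $w$ of length at most $N$.

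The left endpoint of $[w]$ is mapped by some $T^k$, $0\leq k<|w|$, to the left endpoint of some $I_b$. Hence there are $d$ itineraries of length $32N$ which contain, as factors, all itineraries of length at most $16N$. Cut each of them into $32$ pieces of length $N$. A factor consists of whole pieces and of at most two itineraries of length at most $N$. By \eqref{eq:letter},
\[
m(16N)\leq Cd\,\Lambda_d(N)+2m(N)
\]
with an absolute constant $C$. Since $m(1)\leq1$ and $2<16^{1/3}$, \eqref{eq:power} gives $m(N)=O(N^{\gamma_d})$, with a constant depending only on $d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iet}]
After rescaling time we may assume $f\geq1$. Consider functions $F(x,s)=1_J(x)\psi(s)$, where $J\subset I_a$ is an interval and $\psi$ is bounded and supported in $[0,f|_{I_a})$. Countably many of them span a dense subspace of $L^2$. So it suffices to treat the spectral measure $\sigma$ of one such $F$, restricted to a unit interval.

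Let $W_R(\theta)$ be the supremum in Theorem~\ref{thm:sums}, for $\varphi=1_J$, $\xi=1$ and $N=R+\lceil\max f\rceil$. Then
\[
\Big|\int_0^Re(-\theta t)\,F\circ T^f_t\,dt\Big|\leq C\,(W_R(-\theta)+1)
\]
at every point. By the spectral theorem, the $L^2$ norm of this integral is at least $\frac2\pi R\,\sigma(D)^{1/2}$ for every interval $D\ni\theta$ of length $1/(2R)$. Take $R=2^j$, average over $\theta\in D$, and sum over the dyadic intervals $D$ of that length in our unit interval. Theorem~\ref{thm:sums} gives
\[
\sum_D\sigma(D)^{1/2}\leq C'R^{1/2-c}.
\]

Call $D$ heavy if $\sigma(D)>R^{c-1}$. There are $O(R^{1-c})$ heavy intervals, and the others have total mass $O(R^{-c/2})$. By the Borel--Cantelli lemma, $\sigma$-almost every point lies in a heavy interval for all large $j$. So $\sigma$ is carried by a countable union of sets of upper box dimension at most $1-c$. For $T$ itself, use $F=1_J$ and sums in place of integrals.
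\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
The saddle connections in the given direction cut the surface into finitely many cylinders and minimal components. On a cylinder the spectrum is countable. On a minimal component the flow is a special flow over an IET, with a roof which is constant on each interval \cite{MT}. The number of intervals is bounded in terms of the number of separatrices, hence in terms of $g$. Now apply Theorem~\ref{thm:iet}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
We decrease $c$ as needed. Part $(i)$ follows from Theorem~\ref{thm:sums} and the Borel--Cantelli lemma along $N=2^j$. Part $(ii)$ follows from Theorem~\ref{thm:sums} and the inequality $\|P\|_2^2\leq\|P\|_1\|P\|_\infty$. For $(iii)$, by Theorem~\ref{thm:iet} the spectral measure $\sigma$ of $F$ charges a set which meets $O(N^{1-c})$ of the $N$ equal arcs $D$ of the circle. By Cauchy--Schwarz, $N\sum_D\sigma(D)^2$ is at least a constant times $N^{c}$. Integrating the Fej\'er kernel against $\sigma\otimes\sigma$ shows that this quantity is $O(\sum_{|n|\leq N}|\hat\sigma(n)|^2)$.
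\end{proof}

\section{Bounded systems have singular spectrum}\label{sec:bounded}

It remains to prove Proposition~\ref{prop:bounded}. Throughout this section $d\geq2$.

\subsection{Relations among correlations}

Let $\A$ be the ring of finite sums $\sum c_\tau z^\tau$, with complex coefficients and real exponents, and let $\F$ be its field of fractions. Let $\K\supset\F$ be the field of formal series which have finitely many exponents in each half-line $(-\infty,C]$. The \emph{leading coefficient} of a non-zero element of $\K$ is the coefficient of its least exponent. It is multiplicative.

Fix a system $x=(S,h,\chi)$. Put $\zeta_a=\chi_az^{h_a}$ and $\zeta^{(m)}(y)=\chi(v_m(y))z^{h\cdot v_m(y)}$. For $v\in\Z^d$ with sum of coordinates $m$, let $\Gamma_{ab}(v)$ be the measure of the set of $y\in I_a\cap S^{-m}I_b$ with $v_m(y)=v$. It depends continuously on the lengths of the intervals, and it vanishes unless all non-zero coordinates of $v$ have the same sign. The \emph{correlation series} are
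\[
\Gamma_{ab}=\sum_{v\in\Z^d}\Gamma_{ab}(v)\chi(v)z^{h\cdot v}=\sum_{m\in\Z}\int_{I_a\cap S^{-m}I_b}\zeta^{(m)}(y)\,dy .
\]
They are two-sided, with finitely many exponents in each bounded interval. So they can be multiplied by any formal sum whose exponents are bounded. For a matrix $P$ of such sums we write $\langle P,\Gamma\rangle=\sum_{a,b}P_{ab}\Gamma_{ab}$.

\begin{defn}
A \emph{relation} is a matrix $P\in\A^{d\times d}$ whose \emph{value} $\langle P,\Gamma\rangle$ belongs to $\A$. It is \emph{non-trivial} if its value is not zero. A \emph{formal relation} is a matrix $R$ of possibly infinite formal sums, with exponents in a bounded subset of $h\cdot\Z^d$, such that $\langle R,\Gamma\rangle=1$.
\end{defn}

\begin{lem}[From formal to finite relations]\label{lem:finite}
A system with a formal relation has a non-trivial relation.
\end{lem}

\begin{proof}
Let the exponents of the formal relation $R$ lie in $[-L_0,L_0]$. Identify the group $G=h\cdot\Z^d$ with $\Z^r$, and write $\mathcal N(\tau)$ for the Euclidean norm of $\tau\in G$. The inclusion $G\subset\R$ is a non-zero linear form on $\Z^r$. So we can fix $L_1$ such that the set
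\[
B_\varrho=\{\tau\in G:|\tau|\leq L_1,\ \mathcal N(\tau)\leq\varrho\}
\]
has at least a constant times $\varrho^{r-1}$ elements. Put $L=L_0+L_1$.

\smallskip
\noindent{\it Step 1 (truncation).}
Let $T>L$, and let $D$ bound the norms of those exponents of $\Gamma$ which lie in $[-T-L,T+L]$. The shell
\[
B'_\varrho=\{\tau\in G:|\tau|\leq L,\ \varrho<\mathcal N(\tau)\leq\varrho+2D\}
\]
lies within bounded distance of a sphere of radius $\varrho$ in a hyperplane. It has $O(\varrho^{r-2})$ elements, and none if $r=1$ and $\varrho$ is large. For large $\varrho$ we therefore have $\#B_\varrho>d^2\#B'_\varrho$. So there is a non-zero $q\in\A$, with exponents in $B_\varrho$, such that $qR$ has no exponent in $B'_\varrho$.

Let $P_T\in\A^{d\times d}$ be the part of $qR$ with exponents of norm at most $\varrho$, and let $|\tau|\leq T$. If $\mathcal N(\tau)\leq\varrho+D$, the coefficient of $z^\tau$ in $\langle P_T,\Gamma\rangle$ is the same as in $\langle qR,\Gamma\rangle=q$. If $\mathcal N(\tau)>\varrho+D$, both coefficients vanish. Thus $\langle P_T,\Gamma\rangle$ agrees with $q$ on $[-T,T]$.

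\smallskip
\noindent{\it Step 2 (stabilization).}
Let $\mathcal P_T$ be the set of $P\in\A^{d\times d}$ with exponents in $[-L,L]$ such that $\langle P,\Gamma\rangle$ has no exponent with $L<|\tau|\leq T$. It contains $P_T$. The $\F$-spans of the sets $\mathcal P_T$ decrease with $T$, so they are constant for $T\geq T_1$. We may assume $T_1>L+2B$, where $B=d^2L$. We claim that $P=P_{T_1}$ is a relation. By Step 1 it is then non-trivial.

For any $T\geq T_1$, Cramer's rule gives $q_0P=\sum q_jP^{(j)}$ with $P^{(j)}\in\mathcal P_T$ and $q_0\neq0$. Here all the $q_j$ are, up to sign, minors of size at most $d^2$, so their exponents lie in $[-B,B]$. Hence $q_0\langle P,\Gamma\rangle$ has no exponent in $(L+B,T-B]$.

Suppose that $\langle P,\Gamma\rangle$ has an exponent greater than $T_1$, and let $\tau_1$ be the least one. The terms with exponents at most $L$ contribute to $q_0\langle P,\Gamma\rangle$ only exponents at most $L+B$. The remaining terms contribute a series whose least exponent lies in $[\tau_1-B,\tau_1+B]$. For $T>\tau_1+2B$ this is a contradiction. Exponents less than $-T_1$ are excluded in the same way.
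\end{proof}

\subsection{Jump series and the canonical length}

\begin{lem}[Canonical length]\label{lem:length}
The systems on $d$ intervals which have a non-trivial relation form a Borel set. On this set there is a Borel function $\kappa$, with values in $(0,\infty)$, such that
\[
\kappa(\Ind_ax)=\kappa(x)/|I_a|
\]
whenever $\Ind_ax$ is defined.
\end{lem}

\begin{proof}
\noindent{\it Step 1 (jumps).}
Regard $\phi,\psi\in\A^d$ as step functions on $I$, and define series in $\K$ by
\[
\Phi^+\phi(y)=\sum_{m\geq0}\zeta^{(m)}(y)\,\phi(S^my),\qquad
\Phi^-\psi(y)=\sum_{m\geq1}\zeta^{(m)}(S^{-m}y)\,\psi(S^{-m}y).
\]
Each coefficient is a step function of $y$, so the jump of these series at a point is a well-defined element of $\K$. For $y\in I_b$ we have
\begin{equation}\label{eq:functional}
\Phi^+\phi(y)=\phi_b+\zeta_b\,\Phi^+\phi(Sy),\qquad \Phi^-\psi(Sy)=\zeta_b\big(\psi_b+\Phi^-\psi(y)\big).
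\end{equation}
Let $\Theta^+\phi\in\K^{d-1}$ be the vector of jumps of $\Phi^+\phi$ at the cut points of $S$. Let $\Theta^-\psi$ be the vector of jumps of $\Phi^-\psi$ at the cut points of $S^{-1}$. Extend both maps linearly to $\K^d$.

Modulo terms with positive exponents, the matrix of $\Theta^+$ takes differences of consecutive coordinates. The same is true of $\Theta^-$ in the variables $\zeta_b\psi_b$, listed in the order of the intervals $SI_b$. So both maps have rank $d-1$. For the vectors
\[
\omega^+=(1-\zeta_b)_b,\qquad \omega^-=(\zeta_b^{-1}-1)_b
\]
the sums telescope to $\Phi^\pm\omega^\pm=1$. Hence $\ker\Theta^\pm=\K\,\omega^\pm$. (The vector $\omega^+$ is the invariant section of \cite{RS}.)

\smallskip
\noindent{\it Step 2 (definition of $\kappa$).}
Identify $\psi\otimes\phi$ with the matrix $(\psi_a\phi_b)$. Then
\begin{equation}\label{eq:pairing}
\langle\psi\otimes\phi,\Gamma\rangle=\int_I\psi(y)\sum_{m\in\Z}\zeta^{(m)}(y)\,\phi(S^my)\,dy .
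\end{equation}
This vanishes for $\phi=\omega^+$, by telescoping. After the change of variable $y\mapsto S^{-m}y$ in the $m$-th term, we see that it also vanishes for $\psi=\omega^-$. So the kernel of $\Theta=\Theta^-\otimes\Theta^+$ is spanned by relations of value zero.

The $\K$-linear dependences among elements of $\A^{d\times d}$ are generated by the $\A$-linear ones. So the value extends to a $\K$-linear functional on the $\K$-span of all relations. It descends to a functional $\mathcal V$ on the image $W\subset\K^{(d-1)^2}$ of this span under $\Theta$. A non-trivial relation exists if and only if $\mathcal V\neq0$.

In that case choose a basis $p_1,\dots,p_r$ of $W$ with $\mathcal V(p_1)=1$ and $\mathcal V(p_j)=0$ for $j>1$. For an element $p$ of an exterior power of $\K^{(d-1)^2}$, let $[\![p]\!]$ be the largest modulus of the leading coefficients of its non-zero standard coordinates. Put
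\[
\kappa(x)=\frac{[\![p_2\wedge\dots\wedge p_r]\!]}{[\![p_1\wedge p_2\wedge\dots\wedge p_r]\!]},
\]
the empty product being $1$. Another choice of basis multiplies both wedge products by the same element of $\K$. So $\kappa(x)$ is well defined.

\smallskip
\noindent{\it Step 3 (inducing).}
Let $J=I_a$, with first return time $n(y)$. For the moment do not rescale the induced system, and mark its objects with the index $J$. For $y\in J$ put
\[
\phi_J(y)=\sum_{0\leq m<n(y)}\zeta^{(m)}(y)\,\phi(S^my),\qquad
\psi_J(y)=\sum_{0\leq m<n(y)}\zeta^{(m)}(y)^{-1}\psi(S^my).
\]
These are step functions for the induced system. Grouping terms according to the visits to $J$ gives $\Phi^+_J\phi_J=\Phi^+\phi$ and $\Phi^-_J\psi_J=\Phi^-\psi$ on $J$. The towers over $J$ fill $I$ by Lemma~\ref{lem:return}$(iii)$, so the same grouping in \eqref{eq:pairing} gives
\[
\langle\psi_J\otimes\phi_J,\Gamma_J\rangle=\langle\psi\otimes\phi,\Gamma\rangle.
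\]

By \eqref{eq:functional}, if $y$ is interior to some $I_b$, then the jumps of $\Phi^\pm$ at $y$ and at $Sy$ differ by a factor $\zeta_b^{\pm1}$. By Lemma~\ref{lem:return}$(i)$ and $(ii)$, therefore, $\Theta^+_J\phi_J$ and $\Theta^-_J\psi_J$ are obtained from $\Theta^+\phi$ and $\Theta^-\psi$ by a fixed permutation of the coordinates and by multiplying them by monomials with unimodular coefficients. Also, $\omega^\pm$ is sent to the corresponding vector of the induced system. Hence $\phi\mapsto\phi_J$ and $\psi\mapsto\psi_J$ are automorphisms of $\F^d$.

Their tensor product sends relations to relations with the same value. Clearing denominators, we see that every relation of the induced system has a non-zero multiple of this form. So $(W_J,\mathcal V_J)$ is the image of $(W,\mathcal V)$ under a permutation of the coordinates and multiplication by unimodular monomials. This does not change $[\![\,\cdot\,]\!]$, hence it does not change $\kappa$.

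Finally we rescale. Multiplying all exponents by $|J|$ does not affect leading coefficients. Dividing lengths by $|J|$ divides $\mathcal V$ by $|J|$. This replaces $p_1$ by $|J|\,p_1$, and $\kappa$ by $\kappa/|J|$.

\smallskip
\noindent{\it Step 4 (measurability).}
There are countably many possibilities for the permutation and for the group $\{v\in\Z^d:h\cdot v=0\}$, so we may fix both. A relation splits into relations according to the cosets of $h\cdot\Z^d$ in $\R$. So it suffices to consider relations with exponents in $h\cdot\Z^d$. For a finite set $E\subset\Z^d$, the relations whose entries and value have exponents in $h\cdot E$ are the solutions of a countable linear system, whose coefficients are Borel functions of $x$. Gaussian elimination gives a countable family of relations which spans all of them and depends on $x$ in a Borel way. The coefficients of their values, and of the minors of their images under $\Theta$, are Borel. Hence so are the condition $\mathcal V\neq0$, a choice of $p_1,\dots,p_r$, and $\kappa$.
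\end{proof}

\subsection{Proof of Proposition~\ref{prop:bounded}}

Let $x_k=(S_k,h^k,\chi^k)$ be as in the definition of a bounded system, and let $(V_t)$ be the flow of $x_0$. Suppose that a unit vector $F$ has absolutely continuous spectral measure. Then $\rho(t)=\langle V_tF,F\rangle$ tends to $0$ as $|t|\to\infty$.

\smallskip
\noindent{\it Step 1 (correlations along towers).}
The map $S_k$ is the rescaled first return map to an interval $J_k$, and $|J_k|\to0$. The space $X$ is the union of $d$ towers over $J_k$, with heights $H^k=h^k/|J_k|$. Let $G^k_a(s)$, for $0\leq s<H^k_a$, be the average of $F(y,s)$ over the base of the $a$-th tower, and extend it by zero. Let $F_k$ be equal to $G^k_a(s)$ at height $s$ in that tower. The map $F\mapsto F_k$ averages over horizontal segments of length at most $|J_k|$, so $F_k\to F$ in $L^2$. Moreover $|J_k|\,\|G^k_a\|_2^2$ is bounded, because the interval lengths of $S_k$ are bounded below.

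For $v\in\Z^d$ put
\[
Q^k(v)=\overline{\chi^k(v)}\,\rho(v\cdot H^k),\qquad
R^k_{ab}(v)=\overline{\chi^k(v)}\,|J_k|\int_\R G^k_b(s+v\cdot H^k)\,\overline{G^k_a(s)}\,ds .
\]
The function $Q^k$ is positive definite, with $Q^k(0)=1$. By Plancherel's theorem, $R^k_{ab}$ is the Fourier transform of a complex measure on $\T^d$ whose total variation is bounded independently of $k$. Also $R^k_{ab}(v)=0$ when $|h^k\cdot v|\geq\max h^k$.

For $y\in J_k$, the function $F_k(y,\cdot)$ is the sum of the translates of the $G^k_b$ along the itinerary of $y$, multiplied by the weights. Integrating over $y$ gives
\begin{equation}\label{eq:convolution}
\sum_{a,b}\sum_{u\in\Z^d}\Gamma^k_{ab}(u)\,R^k_{ab}(v-u)=\overline{\chi^k(v)}\,\langle V_{v\cdot H^k}F_k,F_k\rangle=Q^k(v)+o(1),
\end{equation}
where $\Gamma^k_{ab}(u)$ refers to $S_k$. For fixed $v$, only a finite set of $u$, independent of $k$, contributes to the sum.

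The triples $(S_k,h^k,Q^k)$ lie in a compact metrizable space, with pointwise convergence in the last coordinate. Let $(S,h,Q)$ be a limit point. Along a further subsequence the $R^k_{ab}$ converge to Fourier transforms $R_{ab}$ of complex measures, which vanish for $|h\cdot v|>\max h$. By \eqref{eq:convolution},
\begin{equation}\label{eq:limit}
\sum_{a,b,u}\Gamma_{ab}(u)\,R_{ab}(v-u)=Q(v).
\end{equation}
If $h\cdot v\neq0$, then $|v\cdot H^k|\to\infty$ along the subsequence, so $Q(v)=0$. Let $m_Q$ be the probability measure on $\T^d$ with $Q(v)=\int\overline{\chi(v)}\,dm_Q(\chi)$.

\smallskip
\noindent{\it Step 2 (for $m_Q$-almost every $\chi$, the system $(S,h,\chi)$ has a formal relation).}
Let $N=\{v\in\Z^d:h\cdot v=0\}$, and let $m$ be the image of $m_Q$ in the dual group $\widehat N$. For all $a,b,v$ there is a unique complex measure $m_{ab,v}$ on $\widehat N$ with
\[
R_{ab}(v+u)=\int\overline{\chi(u)}\,dm_{ab,v}(\chi)\qquad\text{for }u\in N.
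\]
It satisfies $m_{ab,v+u}=\overline{\chi(u)}\,m_{ab,v}$ for $u\in N$. By \eqref{eq:limit}, the measure $\sum_{a,b,u}\Gamma_{ab}(u)\,m_{ab,v-u}$ equals $\overline{\chi(v)}\,m$ if $v\in N$, and vanishes otherwise.

Let $r_{ab,v}$ be the density, with respect to $m$, of the absolutely continuous part of $m_{ab,v}$. For $m_Q$-almost every $\chi\in\T^d$, the number $\chi(v)\,r_{ab,v}(\chi|_N)$ depends only on $h\cdot v$. Denote it by $R^\chi_{ab}(h\cdot v)$. It vanishes for $|h\cdot v|>\max h$, and
\[
\sum_{a,b,u}\Gamma_{ab}(u)\,\chi(u)\,R^\chi_{ab}(h\cdot v-h\cdot u)=
\begin{cases}1&\text{if }h\cdot v=0,\\0&\text{otherwise.}\end{cases}
\]
So $\sum_\tau R^\chi(\tau)z^\tau$ is a formal relation. By Lemma~\ref{lem:finite}, $\kappa(S,h,\chi)$ is defined for $m_Q$-almost every $\chi$.

\smallskip
\noindent{\it Step 3 (stationarity).}
Since the heights stay in a compact set, there are only finitely many possibilities for the letter $a_k$ and its return words. Let $\mathsf M_k$ be the matrix whose columns count the letters of these return words. Then $Q^{k+1}(v)=Q^k(\mathsf M_kv)$.

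Consider the empirical distributions, over $k<K$, of the data consisting of $(S_k,h^k,Q^k)$, $(S_{k+1},h^{k+1},Q^{k+1})$, the letter $a_k$ and its return words. Take a weak limit as $K\to\infty$. We obtain random triples $(S,h,Q)$ and $(S',h',Q')$ with the same law, both almost surely limit points as in Step 1. We also obtain a random letter $a$, with $d$ words and their matrix $\mathsf M$. The cylinders of these words keep a positive length in the limit, so they are the return words to $a$ for $S$. Hence $(S',h')$ is obtained from $(S,h)$ by $\Ind_a$, and $Q'=Q\circ\mathsf M$.

Given these data, choose $\chi$ with law $m_Q$, and define $\chi'$ by $\chi'(v)=\chi(\mathsf Mv)$. Then $\chi'$ has law $m_{Q'}$. So the random systems $x=(S,h,\chi)$ and $x'=(S',h',\chi')=\Ind_ax$ have the same law. By Step 2, $\kappa(x)$ is almost surely defined. By Lemma~\ref{lem:length},
\[
\kappa(x')=\kappa(x)/|I_a|>\kappa(x)\qquad\text{almost surely.}
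\]
This is impossible, since $\arctan\kappa(x)$ and $\arctan\kappa(x')$ have the same expectation. Hence no such $F$ exists, and Proposition~\ref{prop:bounded} is proved.\qed

\end{document}
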